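\documentclass{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\Ker}{\mathrm{Ker}\,}

\numberwithin{equation}{section}

\begin{document}

\title{Compensated compactness for any number of waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Weak continuity, web, resonance, abelian relation, Young measure}

\begin{abstract}
We prove that a product of arbitrarily many bounded functions, each constant
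on the leaves of one foliation of a non-resonant web, depends weakly
continuously on its factors. For three foliations of the plane, this is the
trilinear compensated compactness of Joly, M\'etivier and Rauch. We also show
that a measurable resonance gives a formal abelian relation at almost every
point where it holds. Consequently, products are weakly continuous on a
real-analytic web if and only if the web has no abelian relation.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $U$ be an open subset of $\R^d$, $d\geq 2$. A \emph{web} on $U$ is a family
$\vp=(\vp_1,\dots,\vp_n)$, $n\geq 2$, of real $C^\infty$ functions whose
differentials are pairwise linearly independent at every point. We write
$\wto$ for weak-$*$ convergence in $L^\infty$, and we call the web
\emph{weakly continuous} if
\begin{equation}
\label{eq:wc}
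\prod_{j=1}^n f^\nu_j\circ\vp_j\ \wto\ \prod_{j=1}^n f_j\circ\vp_j
\quad\text{in } L^\infty(U)
\end{equation}
whenever $f^\nu_j\wto f_j$ in $L^\infty(\R)$, $j=1,\dots,n$. In other words,
oscillations carried by the $n$ foliations cannot combine to change the mean
value of the product.

There is an evident obstruction. An \emph{(abelian) relation} at $x\in U$ is
an identity
\begin{equation}
\label{eq:rel}
G_1\circ\vp_1+\dots+G_n\circ\vp_n\ =\ 0
\end{equation}
at $x$; it is \emph{nontrivial} if some $G_j$ is nonconstant (see
\cite{BB}, \cite{PP}). The relation is called \emph{analytic} if each $G_j$ is
a real-analytic germ at $\vp_j(x)$, and \emph{formal} if each $G_j$ is a real
formal power series centred there, the $\vp_j$ being replaced by their Taylor
series. Given a nontrivial analytic relation, the functions $e^{i\nu G_j}$
violate (\ref{eq:wc}). The problem is to decide whether there is any other
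obstruction.

For $n=2$ there is none; this is the simplest case of the div--curl lemma of
Murat and Tartar \cite{Mu}, \cite{Ta}. Joly, M\'etivier and Rauch \cite{JMR}
treated $n=3$, $d=2$. They proved weak continuity in the absence of
resonances (in particular, when the curvature of the web does not vanish),
and used it to describe oscillating solutions of $3\times 3$ semilinear
hyperbolic systems. Christ \cite{Ch1} bounded the corresponding trilinear
integrals by negative Sobolev norms, extending an inequality of Bourgain
\cite{Bo}. He then obtained such a bound for $n=4$ \cite{Ch2}, for analytic
planar webs that have no relation and that satisfy certain auxiliary
hypotheses. For larger $n$, there are estimates for special webs, such as
those coming from polynomial progressions \cite{KMPW}. As far as we know, the
general problem has been open for every $n\geq4$. We solve it here for all $n$
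and $d$.

Let $J^l(x)$ denote the linear mapping that takes an $n$-tuple of polynomials
$G_j$ of degree $\leq l$, with $G_j(\vp_j(x))=0$, to the Taylor polynomial of
order $l$ of $\sum G_j\circ\vp_j$ at $x$.

\begin{theorem}
\label{thm:analytic}
Let $\vp$ be a real-analytic web on a connected open set $U$. Then the
following are equivalent:
\begin{itemize}
\item[(1)] $\vp$ is weakly continuous.
\item[(2)] $\vp$ has no nontrivial analytic relation at any point.
\item[(3)] $J^l(x)$ is injective, for some $x\in U$ and some $l\geq n-1$.
\end{itemize}
\end{theorem}

Theorem \ref{thm:analytic} follows from two results on $C^\infty$ webs. We
call $\vp$ \emph{resonant} if there are Borel functions $\xi_j\colon\R\to\R$
and a set $S\subset U$ of positive measure such that, for every $x\in S$,
\begin{equation}
\label{eq:res}
\sum_{j=1}^n \xi_j(\vp_j(x))\,d\vp_j(x)\ =\ 0
\end{equation}
and the numbers $\xi_j(\vp_j(x))$ are not all zero. The first result allows
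the factors to vary along the leaves.

\begin{theorem}
\label{thm:smooth}
A non-resonant web is weakly continuous. More generally, if $\vp$ is
non-resonant, $u^\nu_j\wto u_j$ in $L^\infty(U)$ and $du^\nu_j\wedge d\vp_j$
is bounded in $L^1_{\mathrm{loc}}(U)$, $j=1,\dots,n$, then
\[
u^\nu_1\cdots u^\nu_n\ \wto\ u_1\cdots u_n\ .
\]
\end{theorem}

The second makes it possible to verify the hypothesis by linear algebra.

\begin{theorem}
\label{thm:formal}
Suppose that Borel functions $\xi_j$ satisfy \emph{(\ref{eq:res})} on a
measurable set $S$. Then, at almost every $x\in S$, there is a formal relation
\emph{(\ref{eq:rel})} with $G_j'(\vp_j(x))=\xi_j(\vp_j(x))$, $j=1,\dots,n$. In
particular, a web is non-resonant if the points that carry a nontrivial formal
relation form a null set.
\end{theorem}

We obtain a closed system of equations for the Young measures of a
non-resonant semilinear hyperbolic system of any size (cf.\ \cite{Ta} for
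$n=2$ and \cite{JMR} for $n=3$):

\begin{corollary}
\label{cor:young}
Let $\vp$ be a non-resonant web on $U\subset\R^2$, and let $X_j$ be
nowhere-zero smooth vector fields such that $X_j\vp_j=0$. Let
$u^\nu\colon U\to\R^n$ be uniformly bounded solutions of
\[
X_ju_j\ =\ b_j(x,u)\ ,\qquad j=1,\dots,n\ ,
\]
where the $b_j$ are continuous. If $u^\nu_j$ has Young measure $m_{j,x}$ for
each $j$, then $u^\nu$ has Young measure
$m_x=m_{1,x}\otimes\dots\otimes m_{n,x}$, and, for all $H\in C^1(\R)$,
\[
X_j\int H\,dm_{j,x}\ =\ \int H'(v_j)\,b_j(x,v)\,dm_x(v)\ .
\]
\end{corollary}

We prove Theorem \ref{thm:smooth} by induction on $n$. After reduction to a
single frequency scale, the theorem for $n-1$ factors computes the
semiclassical measure of their product, and the last factor can correlate with
this product only through a common atom. The reduction of an oscillatory
problem of this kind to a linear functional equation for measurable
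frequencies is central also in \cite{Ch2}, where the equation is handled by a
sublevel set inequality with three terms \cite{Ch3}. Corollary
\ref{cor:sublevel} below is a qualitative sublevel set theorem for any number
of terms.

\begin{remark}
\label{rem:rate}
By weak compactness, (\ref{eq:wc}) implies that, for $\chi\in C^\infty_c(U)$
and functions $f_j$ with $|f_j|\leq1$ supported in a fixed bounded interval,
\[
\Big|\int\chi\prod_j f_j\circ\vp_j\Big|\ \leq\
\omega\big(\min_j\|f_j\|_{H^{-1}}\big)\ ,
\]
where $\omega(t)\to0$ as $t\to 0$. In the cases covered by \cite{Ch1},
\cite{Ch2}, one can take $\omega(t)=Ct^c$. Our argument gives no rate, and we
do not prove a power bound for general $n$.
\end{remark}

\section{Techniques}
\label{sec:techniques}

Fix a web $\vp$ and a function $\chi\in C^\infty_c(U)$. For bounded measurable
functions $f_j\colon\R\to\C$, set
\[
T(f)\ =\ T(f_1,\dots,f_n)\ :=\ \int\chi\,\prod_{j=1}^n f_j\circ\vp_j\ dx\ .
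\]
When working with $T$, we replace the $\vp_j$ by functions in
$C^\infty_c(\R^d)$ that agree with them on a bounded open neighbourhood
$\Omega$ of $\supp\chi$. The \emph{spectrum} of a function is the support of
its Fourier transform. By Bernstein's inequality,
$\|h'\|_\infty\leq\la\|h\|_\infty$ if $h$ has spectrum in $[-\la,\la]$.

\subsection{Reduction to one frequency scale}
The following lemma uses a paraproduct decomposition, in the manner of Bony
\cite{Bony}.

\begin{lemma}
\label{lem:scale}
Assume that $T(h^\nu)\to0$ whenever $\la_\nu\to\infty$, the $h^\nu_j$ are
uniformly bounded with spectrum in $[-2\la_\nu,2\la_\nu]$, and, for some fixed
$i$, the spectrum of $h^\nu_i$ is disjoint from $(-\la_\nu/2,\la_\nu/2)$. Then
$T(f^\nu)\to T(f)$ whenever $f^\nu_j\wto f_j$, $j=1,\dots,n$.
\end{lemma}

\begin{proof}
It is enough to consider functions with $|f_j|\leq1$, supported in a fixed
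bounded interval. The constants below are uniform for such functions. Let
$P_k$ be the Fourier multiplier $\psi(2^{-k}\xi)$, where
$\psi\in C^\infty_c(-2,2)$ equals $1$ on $[-1,1]$, and put
$\Delta_k=P_k-P_{k-1}$. These operators are uniformly bounded on $L^\infty$,
and $T(P_kf)\to T(f)$. Set
\begin{equation}
\label{eq:Dk}
\begin{aligned}
D_k(f)\ &:=\ T(P_kf)-T(P_{k-1}f)\\
&\phantom{:}=\ \sum_{i=1}^n T(P_kf_1,\dots,P_kf_{i-1},\Delta_kf_i,
P_{k-1}f_{i+1},\dots,P_{k-1}f_n)\ .
\end{aligned}
\end{equation}
By hypothesis, $\ve_k:=\sup_f|D_k(f)|\to0$. We claim that, for a suitable
integer $q\geq1$ and all large $k$,
\begin{equation}
\label{eq:three}
|D_k(f)|\ \leq\ C\,(2^{-k/3}+b_k^3)\ ,\qquad
b_k^2\ :=\ \sum_{j=1}^n\ \sum_{k-q<k'\leq k}\|\Delta_{k'}f_j\|_2^2\ .
\end{equation}

In the $i$th term of (\ref{eq:Dk}), write each argument with index $j\neq i$
as the sum of the \emph{low} function $P_{k-q}f_j$ and a \emph{high}
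remainder; we count $\Delta_kf_i$ as high too. High functions have $L^2$ norm
at most $Cb_k$. Let $T(h)$ be one of the terms obtained by expanding.

Suppose that three of the $h_j$ are high; say $h_1,h_2,h_3$. Since
$(\vp_1,\vp_2)$ and $\vp_3$ are submersions,
\[
|T(h)|\ \leq\ C\,\|(h_1\circ\vp_1)(h_2\circ\vp_2)\|_{L^2(\supp\chi)}\,
\|h_3\circ\vp_3\|_{L^2(\supp\chi)}\ \leq\ Cb_k^3\ .
\]

Suppose that at most two are high. If $x\in\supp\chi$ and each $\xi_j$ lies in
the spectrum of $h_j$, then $|\xi_i|\geq2^{k-1}$, while
$|\xi_j|\leq 2^{k-q+1}$ for the low functions. By pairwise independence,
\begin{equation}
\label{eq:gap}
\Big|\sum_j\xi_j\,d\vp_j(x)\Big|\ \geq\ c\,2^k
\end{equation}
for some $c>0$, once $q$ has been fixed large enough. Let $w$ be a Schwartz
function on $\R^d$ with integral $1$ and spectrum in the unit ball, and let
$\rho=2^{-2k/3}$. In the integral $T(h)$, replace $x$ by $x+\rho z$ and
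integrate against $w(z)$. Taylor's formula and Bernstein's inequality give
\[
T(h)\ =\ \int\chi(x)\int w(z)\prod_jh_j\big(\vp_j(x)+\rho\,d\vp_j(x)z\big)
\,dz\,dx\ +\ O(\rho+2^k\rho^2)\ .
\]
By (\ref{eq:gap}) and Fourier inversion, the inner integral vanishes as soon
as $c2^k\rho>1$. This proves (\ref{eq:three}).

Plancherel's theorem gives $\sum_kb_k^2\leq C$. Therefore, for large $k_0$,
\[
|T(f)-T(P_{k_0}f)|\ \leq\ \sum_{k>k_0}\ve_k^{1/3}\,|D_k(f)|^{2/3}
\ \leq\ C\sup_{k>k_0}\ve_k^{1/3}\ ,
\]
uniformly in $f$. For fixed $k_0$, we have
$P_{k_0}f^\nu_j\to P_{k_0}f_j$ pointwise and boundedly, and the lemma follows.
\end{proof}

\subsection{Semiclassical measures}
We need the semiclassical (or Wigner) measures of G\'erard \cite{Ge} and Lions
and Paul \cite{LP}, together with the orthogonality of sequences whose
measures are mutually singular (see \cite{GMMP}). For bounded sequences, the
construction is elementary. If $M$ is a finite measure on $\R^d$, we write
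$\widehat M(z)=\int e^{iz\cdot\xi}\,dM(\xi)$.

\begin{lemma}
\label{lem:wigner}
Let $\la_\nu\to\infty$, and let $w^\nu\colon\R^d\to\C^N$ (here $d\geq1$)
satisfy $|w^\nu|\leq C$ and $|\nabla w^\nu|\leq C\la_\nu$. After passing to a
subsequence, there is a Borel family of finite measures $M_x$ on $\R^d$, with
values in the nonnegative Hermitian $N\times N$ matrices, such that, for every
$z\in\R^d$,
\[
w^\nu(x+z/\la_\nu)\,w^\nu(x)^*\ \wto\ \widehat M_x(z)\ .
\]
The functions $\widehat M_x$ are uniformly bounded and uniformly Lipschitz.
\end{lemma}

\begin{proof}
The left-hand sides are uniformly bounded and uniformly Lipschitz functions of
$z$ with values in $L^\infty$. Hence a subsequence converges weakly for every
$z$; call the limit $c_z$. Since translation is continuous on $L^1$,
\[
w^\nu(x+z/\la_\nu)\,w^\nu(x+z'/\la_\nu)^*\ \wto\ c_{z-z'}(x)\ .
\]
It follows that, for almost every $x$, the function $z\mapsto c_z(x)$ on
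$\Q^d$ is positive definite and Lipschitz. Extend it to $\R^d$ by continuity
and apply Bochner's theorem. On the exceptional null set, put $M_x=0$.
\end{proof}

\begin{remark}
\label{rem:orth}
Suppose that $w^\nu=(u^\nu,v^\nu)$. Let $\sigma_x$, $\tau_x$ be the diagonal
entries of $M_x$, and $\rho_x$ the upper right entry. Then
$|\rho_x(E)|^2\leq\sigma_x(E)\tau_x(E)$ for all Borel sets $E$. Thus the weak
limit $\rho_x(\R^d)$ of $u^\nu\overline{v^\nu}$ vanishes wherever $\sigma_x$
and $\tau_x$ are mutually singular.
\end{remark}

\begin{lemma}
\label{lem:atoms}
\emph{(1)} Let $\mu_1,\dots,\mu_m$ be finite positive measures on $\R$, and let
$W$ be a linear subspace of $\R^m$ that contains no coordinate axis. Then the
restriction of $\mu_1\otimes\dots\otimes\mu_m$ to $W$ is carried by the points
$\xi$ such that $\xi_j$ is an atom of $\mu_j$, for every $j$.

\emph{(2)} Let $\mu_y$, $y\in\R$, be a Borel family of finite positive
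measures on $\R$. Then there are countably many Borel functions whose values
at each $y$ include all atoms of $\mu_y$.
\end{lemma}

\begin{proof}
A line parallel to the $j$th axis meets $W$ in at most one point. By Fubini's
theorem, $W$ has measure zero if $\mu_j$ is replaced by its continuous part;
this gives (1). For (2), take the functions
$y\mapsto\inf\{\xi\colon\mu_y((-\infty,\xi])\geq t\}$, where $t>0$ is rational
(with value $0$ if the set is empty).
\end{proof}

\subsection{Jets}
The next lemma is a form of the classical finiteness of the space of abelian
relations \cite{BB}, \cite{PP}.

\begin{lemma}
\label{lem:jets}
\emph{(1)} The web has no nontrivial formal relation at $x$ if and only if
$J^l(x)$ is injective for some $l\geq n-1$.

\emph{(2)} Every formal relation of a real-analytic web is analytic.
\end{lemma}

\begin{proof}
If $l\geq n-1$, then the $l$th powers of the linear forms $d\vp_j(x)$ are
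linearly independent (restrict them to a general plane, and use the
Vandermonde determinant). So truncation $\Ker J^{l+1}(x)\to\Ker J^l(x)$ is
injective, and is therefore bijective for large $l$. The inverse limit of
these kernels is the space of formal relations without constant terms, and (1)
follows.

For (2), let $Y$ be the vector of formal series $G_j^{(k)}\circ\vp_j$,
$1\leq j\leq n$, $0\leq k\leq n-2$. Take all derivatives of order $n-1$ of
(\ref{eq:rel}). By the independence above, we can solve for the
$G_j^{(n-1)}\circ\vp_j$ as linear combinations of the entries of $Y$, with
analytic coefficients. Hence $dY=AY$, where $A$ is a matrix of analytic
$1$-forms. Contract with the Euler vector field centred at $x$. The
homogeneous components $Y_k$ of $Y$ then satisfy
$kY_k=\sum_{i=1}^kA_iY_{k-i}$, where $A_i$ is homogeneous of degree $i$ and
$|A_i|\leq R^i$ on the complex unit ball, for some $R$. By induction,
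$|Y_k|\leq R^k|Y_0|$ on this ball. So each $G_j\circ\vp_j$ converges, and so
does $G_j$.
\end{proof}

\section{Measurable solutions and formal solutions}
\label{sec:regularity}

Let $\vp$ be any web, and let $a_1,\dots,a_n\colon U\to\R^N$ be nowhere-zero
$C^\infty$ mappings. For an $n$-tuple $g$ of real functions of one variable,
put
\[
\cL g\ :=\ \sum_{j=1}^n(g_j\circ\vp_j)\,a_j\ .
\]

\begin{proposition}
\label{prop:reg}
Suppose that the $g_j$ are Borel functions and that $\cL g=0$ on a measurable
set $S$. Then, for almost every $x\in S$, there are formal power series
$\hat g_j$ at $\vp_j(x)$, with constant terms $g_j(\vp_j(x))$, such that
$\cL\hat g=0$ formally at $x$.
\end{proposition}

Regularity of measurable solutions of functional equations on an open set is a
classical subject; see \cite{Ja}. Here $S$ need not have interior points, and
its density at a point may tend to $1$ arbitrarily slowly. We use a blow-up
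argument, followed by an iteration of Campanato type.

\subsection{Polynomial approximation}
Assume that $S$ is a Borel set and that $0$ is a density point of $S$. By an
affine change of each $\vp_j$, we can assume that $\vp_j(0)=0$ and that
$\ell_j:=d\vp_j(0)$ has norm $1$. Choose a linear mapping
$\pi_j\colon\R^d\to\R^{d-1}$ such that $(\ell_j,\pi_j)$ is an isometry. Then
$(\vp_j,\pi_j)$ is a coordinate system near $0$. Let $B_r$ be the open ball of
radius $r$ centred at $0$. For small $r$ and $|y|\leq r$, the piece of leaf
\[
\Lambda_j(y,r)\ :=\ \{\vp_j=y,\ |\pi_j|\leq r\}
\]
in this coordinate chart lies in $B_{2r}$. We give it Lebesgue measure in the
coordinates $\pi_j$. Let $E_j(r)$ be the set of $y\in[-r,r]$ such that at
least half of $\Lambda_j(y,r)$ lies in $S$. By Fubini's theorem,
\begin{equation}
\label{eq:good}
\big|[-r,r]\setminus E_j(r)\big|\ =\ o(r)\ .
\end{equation}
For an $n$-tuple $h$ of functions, set
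\[
\|h\|_r\ :=\ \max_j\ \sup_{E_j(r)}|h_j|\ .
\]

Fix $l\geq n-1$. Let $\cP$ be the space of $n$-tuples of real polynomials of
degree $\leq l$, and let $|p|$ be the largest absolute value of a coefficient
of $p\in\cP$. Let $C_l\geq1$ be a bound for the coefficients of any polynomial
of degree $\leq l$ that is bounded by $1$ on $I:=(-1/2,1/2)$.

\begin{lemma}
\label{lem:step}
Let $\ve>0$. The following holds for all sufficiently small $r$. If $p\in\cP$
and $t>0$ satisfy
\[
\|g-p\|_r\ \leq\ t\ ,\qquad |p|\,r^{l+1/2}\ \leq\ t\ ,
\]
then there exists $q\in\cP$ such that $|q|\leq C_l$ and
$\|g-p-t\,q(\cdot/r)\|_{r/10}\leq\ve t$.
\end{lemma}

\begin{proof}
Suppose that the assertion fails for a sequence of triples $(r,p,t)$ with
$r\to0$. All limits below are taken along this sequence, and we pass to
subsequences freely. Put
\[
\vp_j^r(x)=\vp_j(rx)/r\ ,\quad a_j^r(x)=a_j(rx)\ ,\quad
\cL^rh=\sum_j(h_j\circ\vp^r_j)\,a^r_j\ .
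\]
Then $\vp^r_j\to\ell_j$ and $a^r_j\to a_j(0)$, with all derivatives, uniformly
on bounded sets. Set
\[
\tilde h_j(y)=(g_j-p_j)(ry)/t\ ,\qquad \Psi^r(x)=-(\cL p)(rx)/t\ ,
\]
so that
\begin{equation}
\label{eq:rescaled}
\cL^r\tilde h(x)\ =\ \Psi^r(x)\quad\text{if } rx\in S\ .
\end{equation}
Let $h_j(y)=\tilde h_j(y)$ if $ry\in E_j(r)$, and $h_j(y)=0$ otherwise. Then
$|h_j|\leq1$. By (\ref{eq:good}), $\cL^rh=\Psi^r$ on $D:=B_{1/2}$, outside a
set of measure $o(1)$.

By Taylor's formula, $\Psi^r$ differs on $D$ from a polynomial mapping of
degree $\leq l$ by $O(|p|r^{l+1}/t)=O(r^{1/2})$. These polynomials are
uniformly bounded outside sets of measure $o(1)$, so their coefficients are
bounded. We can therefore assume that $\Psi^r$ converges uniformly on $D$ to a
polynomial mapping $\Psi$ of degree $\leq l$. Then $\cL^rh\to\Psi$ in
$L^1(D)$.

We can also assume that $h_j\wto q_j$. Changing variables, we see that
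$h_j\circ\vp^r_j\wto q_j\circ\ell_j$, so that
\[
\sum_j(q_j\circ\ell_j)\,a_j(0)\ =\ \Psi\quad\text{on } D\ .
\]
Fix $j$. For each $i\neq j$, differentiate this identity once in a direction
that lies in $\Ker\ell_i$ but not in $\Ker\ell_j$. Only the $j$th term
survives, and we find that $q_j^{(n-1)}$ is a polynomial of degree
$\leq l-n+1$ on $I$. Thus $q_j$ coincides on $I$ with a polynomial of degree
$\leq l$. From now on, $q_j$ denotes this polynomial. We have $|q|\leq C_l$,
and $\cL^rq\to\Psi$ uniformly on $D$.

Next we show that the convergence is strong. Put
$e_j=((h_j-q_j)\circ\vp^r_j)\,a^r_j$. The $e_j$ are bounded on $D$, and
$\sum_je_j\to0$ in $L^1(D)$. Let $\eta\in C_c(D)$. If $i\neq j$, then
\[
\int\eta\,\langle e_i,e_j\rangle\ =\
\iint(h_i-q_i)(y)\,(h_j-q_j)(y')\,w^r(y,y')\,dy\,dy'\ ,
\]
where $w^r$ is the density of the image of
$\eta\langle a^r_i,a^r_j\rangle\,dx$ under $(\vp^r_i,\vp^r_j)$. For small $r$
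the $w^r$ are supported in $I^2$, and they converge in $L^1$ because $\ell_i$
and $\ell_j$ are independent. So the integral tends to $0$. Therefore
$\int\eta|e_j|^2\to0$. Since $a_j(0)\neq0$, we conclude, using
(\ref{eq:good}), that
\begin{equation}
\label{eq:measure}
\tilde h_j\ \to\ q_j\quad\text{in measure on } I\ .
\end{equation}

Finally, suppose that $ry\in E_j(r/10)$. The set
$\Lambda=r^{-1}\Lambda_j(ry,r/10)$ lies in $B_{1/5}$, and at least half of it
lies in $r^{-1}S$. For $i\neq j$ and small $r$, the function $\vp^r_i$ maps
$\Lambda$ into $I$, and the image of the normalized measure on $\Lambda$ has
density bounded independently of $r$ and $y$, because $\ell_i$ is not zero on
$\Ker\ell_j$. By (\ref{eq:measure}), there is a point $x\in\Lambda$ such that
$rx\in S$ and
\[
(\tilde h_i-q_i)(\vp^r_i(x))\ =\ o(1)\quad\text{for all } i\neq j\ ,
\]
where $o(1)$ is uniform in $y$. At this point,
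$\cL^r(\tilde h-q)(x)=o(1)$, by (\ref{eq:rescaled}). Hence
$(\tilde h_j-q_j)(y)=o(1)$, uniformly in $y$. In other words,
$\|g-p-t\,q(\cdot/r)\|_{r/10}=o(t)$, contrary to the choice of the sequence.
\end{proof}

\subsection{Construction of the formal solution}

\begin{proof}[Proof of Proposition \ref{prop:reg}]
We can take $S$ to be the Borel set $\{\cL g=0\}$. It is a countable union of
sets on which all $g_j\circ\vp_j$ are bounded, so we can assume, after
truncation, that $|g_j|\leq M$ everywhere, where $M>0$. Almost every $x\in S$
is a density point of $S$ such that each $g_j$ is approximately continuous at
$\vp_j(x)$. Take such a point as the origin, and normalize as above.

Fix $l\geq n-1$, and let $\ve=10^{-l-1/4}$. Choose a power $r_0$ of $10$ so
small that Lemma \ref{lem:step} holds for all $r\leq r_0$ and that
$3C_lr_0^{1/2}\leq1$. Put $r_k=10^{-k}r_0$ and $t_k=\ve^kM$. Starting from
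$p^0=0$, we use the lemma to define
\[
p^{k+1}\ =\ p^k+t_k\,q^k(\cdot/r_k)\ ,\qquad |q^k|\leq C_l\ ,
\]
in such a way that $\|g-p^k\|_{r_k}\leq t_k$ for all $k$. The second
hypothesis of the lemma holds at each step, since
\[
|p^k|\ \leq\ \sum_{i<k}C_l\,t_i\,r_i^{-l}\ =\
C_lMr_0^{-l}\sum_{i<k}10^{-i/4}\ \leq\ 3C_lMr_0^{-l}\ ,
\]
and hence $|p^k|r_k^{l+1/2}\leq M\,10^{-k(l+1/2)}\leq t_k$. The same estimate
shows that $p^k$ converges to some $p\in\cP$. For $|y|\leq r_k$,
\[
|(p_j-p^k_j)(y)|\ \leq\ (l+1)C_l\sum_{i\geq k}t_i\,(r_k/r_i)^l\ \leq\
3(l+1)C_l\,t_k\ .
\]
Thus, as $r\to0$ through powers of $10$,
\begin{equation}
\label{eq:taylor}
\|g-p\|_r\ =\ O(r^{l+1/4})\ .
\end{equation}

Suppose that a smooth function is $o(r^l)$ on $B_{r/2}$ outside a set of
relative measure $o(1)$, for a sequence of radii $r\to0$. Then its Taylor
polynomial of order $l$ at $0$ vanishes (consider the nonzero homogeneous term
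of lowest degree). By (\ref{eq:good}) and (\ref{eq:taylor}), this applies to
$\cL p$. In one variable, it also shows that the polynomials obtained for $l$
and for $l+1$ agree up to order $l$. As $l\to\infty$, they therefore define
formal series $\hat g_j$ such that $\cL\hat g=0$. Approximate continuity and
(\ref{eq:taylor}) give $\hat g_j(0)=g_j(0)$.
\end{proof}

\section{Proofs of the main theorems}
\label{sec:proofs}

\begin{lemma}
\label{lem:induction}
Let $n\geq3$. Suppose that $(\vp_1,\dots,\vp_n)$ is non-resonant and that
$(\vp_1,\dots,\vp_{n-1})$ is weakly continuous. Then $(\vp_1,\dots,\vp_n)$ is
weakly continuous.
\end{lemma}

\begin{proof}
Since $C^\infty_c(U)$ is dense in $L^1(U)$, it suffices to check the
hypothesis of Lemma \ref{lem:scale} for each $\chi$. Let $\la_\nu$, $h^\nu_j$
and $i$ be as in that lemma, and suppose that $T(h^\nu)$ tends to a nonzero
limit along a subsequence. Put
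\[
u^\nu\ =\ \prod_{j<n}h^\nu_j\circ\vp_j\ ,\qquad
v^\nu\ =\ \overline{h^\nu_n\circ\vp_n}\ ,
\]
so that $T(h^\nu)=\int\chi\,u^\nu\overline{v^\nu}$. By Bernstein's inequality,
Lemma \ref{lem:wigner} applies to each sequence $h^\nu_j$ and to the pair
$(u^\nu,v^\nu)$. We get measures $\mu_{j,y}$ on $\R$, and measures
$\sigma_x$, $\tau_x$ on $\R^d$ as in Remark \ref{rem:orth}.

First we note that
\begin{equation}
\label{eq:nozero}
\mu_{i,y}(\{0\})\ =\ 0\quad\text{for almost every } y\ .
\end{equation}
Indeed, let $\theta$ be a Schwartz function such that $\widehat\theta$ is
nonnegative, is supported in $(-1/2,1/2)$, and equals $1$ at $0$. Then
$\int\theta(s)\,h^\nu_i(y+s/\la_\nu)\,ds=0$. Multiplying by
$\overline{h^\nu_i(y)}$ and passing to the weak limit, we get
$\int\widehat\theta\,d\mu_{i,y}=0$ almost everywhere.

Next we compute $\sigma_x$. Fix $z\in\R^d$. Let $Q\subset\Omega$ be a cube of
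side $\delta$ with centre $x_Q$, and set
\[
s_j\ =\ d\vp_j(x_Q)z\ ,\qquad
F^\nu_j(y)\ =\ h^\nu_j(y+s_j/\la_\nu)\,\overline{h^\nu_j(y)}\ .
\]
Since $h^\nu_j$ has Lipschitz constant $O(\la_\nu)$, we have, for $x\in Q$,
\[
u^\nu(x+z/\la_\nu)\,\overline{u^\nu(x)}\ =\
\prod_{j<n}F^\nu_j(\vp_j(x))\ +\ O(\delta+\la_\nu^{-1})\ ,
\]
with a constant independent of $Q$. Now
$F^\nu_j\wto\widehat\mu_{j,y}(s_j)$, and the product has only $n-1$ factors.
By hypothesis, it converges weakly to the product of the limits. The functions
$\widehat\mu_{j,y}$ are uniformly Lipschitz, so that, almost everywhere on
$Q$,
\[
\widehat\sigma_x(z)\ =\
\prod_{j<n}\widehat\mu_{j,\vp_j(x)}\big(d\vp_j(x)z\big)\ +\ O(\delta)\ .
\]
Let $\delta\to0$, and let $z$ range over $\Q^d$. It follows that, for almost
every $x\in\Omega$, the measure $\sigma_x$ is the image of
$\bigotimes_{j<n}\mu_{j,\vp_j(x)}$ under the linear mapping
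\[
\Phi_x\colon\ (\xi_1,\dots,\xi_{n-1})\ \mapsto\ \sum_{j<n}\xi_j\,d\vp_j(x)\ .
\]
The same argument with a single factor shows that $\tau_x$ is the image of
$\mu_{n,\vp_n(x)}$ under $\xi_n\mapsto-\xi_n\,d\vp_n(x)$.

By Remark \ref{rem:orth}, there is a set of points $x\in\Omega$ of positive
measure for which $\sigma_x$ and $\tau_x$ are not mutually singular. The
measure $\tau_x$ is carried by the line $L_x=\R\,d\vp_n(x)$. The subspace
$\Phi_x^{-1}(L_x)$ contains no coordinate axis, because $d\vp_j(x)\notin L_x$
for $j<n$. By Lemma \ref{lem:atoms}(1), the restriction of $\sigma_x$ to $L_x$
is purely atomic, and its atoms are images of tuples of atoms. So $\sigma_x$
and $\tau_x$ have a common atom, and there are atoms $\xi_j$ of
$\mu_{j,\vp_j(x)}$, $j=1,\dots,n$, such that
\[
\sum_{j=1}^n\xi_j\,d\vp_j(x)\ =\ 0\ .
\]
By (\ref{eq:nozero}), $\xi_i\neq0$, except for $x$ in a null set. By Lemma
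\ref{lem:atoms}(2), each $\xi_j$ is the value at $\vp_j(x)$ of one of
countably many Borel functions. Some $n$-tuple of these functions occurs for a
set of points $x$ of positive measure. Thus $\vp$ is resonant, which is a
contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Theorem {\ref{thm:smooth}}}]
If $n=2$, we can locally take $\vp_1$, $\vp_2$ as the first two coordinates.
Then (\ref{eq:wc}) is clear for test functions that are products of functions
of one variable, and their span is dense in $L^1$. A subfamily of a
non-resonant web is non-resonant. Hence the first assertion follows by
induction from Lemma \ref{lem:induction}.

The second assertion is local. Let $B$ be a small ball. For each $j$, choose
coordinates $(\vp_j,\pi_j)$, and a box $I_j\times K_j$ in these coordinates
that contains $B$ and is relatively compact in $U$; here $K_j$ is a cube in
$\R^{d-1}$. Divide $K_j$ into cubes of side $\delta$, and let $A_j$ be the
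operator that averages in the variables $\pi_j$ over each of these cubes. The
derivatives of $u^\nu_j$ with respect to $\pi_j$ are bounded in $L^1$ of the
box. By the Poincar\'e inequality,
\[
\|u^\nu_j-A_ju^\nu_j\|_{L^1(B)}\ \leq\ C\delta\ ,
\]
and the same bound holds for the weak limit $u_j$. The ball $B$ splits into
finitely many measurable sets, independent of $\nu$, on each of which every
$A_ju^\nu_j$ has the form $f^\nu_j\circ\vp_j$ with $f^\nu_j$ weakly
convergent. By the first assertion, $\prod A_ju^\nu_j\wto\prod A_ju_j$ on $B$.
Since all factors are uniformly bounded, we can let $\delta\to0$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem {\ref{thm:formal}}}]
Apply Proposition \ref{prop:reg} with $a_j=d\vp_j$ and $g_j=\xi_j$. Let $G_j$
be the primitive of $\hat g_j$ without constant term. Then the formal series
$\sum G_j\circ\vp_j$ has zero constant term and zero differential.
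\end{proof}

\begin{proof}[{\bf Proof of Theorem {\ref{thm:analytic}}}]
Suppose that a nontrivial analytic relation holds on a small ball $B$. Let
$f^\nu_j=e^{i\nu G_j}$ on $\vp_j(B)$, and $f^\nu_j=0$ elsewhere. Along a
subsequence, all $f^\nu_j$ converge weakly. If $G_j$ is nonconstant, the limit
is $0$, by the Riemann--Lebesgue lemma. But $\prod f^\nu_j\circ\vp_j=1$ on
$B$. So (1) implies (2). By Lemma \ref{lem:jets}, (2) implies (3).

Assume (3). Some maximal minor of $J^l(x)$ is then a nonzero analytic function
on $U$, so $J^l(x)$ is injective for almost every $x$. By Lemma
\ref{lem:jets}(1) and Theorem \ref{thm:formal}, the web is non-resonant, and
(1) follows from Theorem \ref{thm:smooth}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:young}]
The function $u^\nu_j$ is locally Lipschitz along almost every integral curve
of $X_j$. So, for $H\in C^1(\R)$,
\begin{equation}
\label{eq:chain}
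X_j\,H(u^\nu_j)\ =\ H'(u^\nu_j)\,b_j(x,u^\nu)\ ,
\end{equation}
and the right-hand side is locally uniformly bounded. Theorem
\ref{thm:smooth} therefore applies to the functions $H_j(u^\nu_j)$, for any
polynomials $H_j$. By the Stone--Weierstrass theorem, the Young measure of
$u^\nu$ is $m_x$. Now pass to the limit in (\ref{eq:chain}).
\end{proof}

\begin{corollary}
\label{cor:sublevel}
Let $\vp$ be non-resonant, and let $\cL$ be as in Section
\ref{sec:regularity}. Suppose that, at almost every point, $\cL\hat g=0$ has
no nonzero formal solution. Then, for every compact $K\subset U$ and every
$M\geq1$,
\[
\big|\{x\in K\colon\ |\cL g(x)|\leq\ve,\ \ \max_j|g_j(\vp_j(x))|\geq1\}\big|
\ \to\ 0\quad\text{as } \ve\to0\ ,
\]
uniformly over all Borel functions $g_j$ with $|g_j|\leq M$.
\end{corollary}

\begin{proof}
Suppose that the measure is at least $\delta>0$ for a sequence $g^\nu$ and
numbers $\ve_\nu\to0$. We can assume that $g^\nu_j$ has a Young measure
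$m_{j,y}$. By Theorem \ref{thm:smooth}, the Young measure of
$(g^\nu_j\circ\vp_j)_j$ is $m_x=\bigotimes_jm_{j,\vp_j(x)}$. For every
$\ve>0$, the closed set
\[
\Big\{(x,v)\in K\times[-M,M]^n\colon\ \Big|\sum_jv_ja_j(x)\Big|\leq\ve,\ \
\max_j|v_j|\geq1\Big\}
\]
then has measure at least $\delta$ for $dm_x\,dx$. The same is therefore true
for $\ve=0$. Lemma \ref{lem:atoms} provides Borel functions $g_j$ such that
$\cL g=0$ and $\max_j|g_j\circ\vp_j|\geq1$ on a set of positive measure. This
contradicts Proposition \ref{prop:reg}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB}
W. Blaschke and G. Bol, \emph{Geometrie der Gewebe}, Springer, Berlin, 1938.

\bibitem{Bony}
J.-M. Bony, \emph{Calcul symbolique et propagation des singularit\'es pour les
\'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ecole
Norm. Sup. (4) \textbf{14} (1981), 209--246.

\bibitem{Bo}
J. Bourgain, \emph{A nonlinear version of Roth's theorem for sets of positive
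density in the real line}, J. Analyse Math. \textbf{50} (1988), 169--181.

\bibitem{Ch1}
M. Christ, \emph{On trilinear oscillatory integral inequalities and related
topics}, arXiv preprint, 2020.

\bibitem{Ch2}
M. Christ, \emph{On implicitly oscillatory quadrilinear integrals}, arXiv
preprint, 2022.

\bibitem{Ch3}
M. Christ, \emph{A three term sublevel set inequality}, arXiv preprint, 2022.

\bibitem{Ge}
P. G\'erard, \emph{Mesures semi-classiques et ondes de Bloch}, S\'eminaire sur
les \'Equations aux D\'eriv\'ees Partielles 1990--1991, Exp. XVI, \'Ecole
Polytechnique, Palaiseau, 1991.

\bibitem{GMMP}
P. G\'erard, P.A. Markowich, N.J. Mauser and F. Poupaud, \emph{Homogenization
limits and Wigner transforms}, Comm. Pure Appl. Math. \textbf{50} (1997),
323--379.

\bibitem{Ja}
A. J\'arai, \emph{Regularity properties of functional equations in several
variables}, Springer, New York, 2005.

\bibitem{JMR}
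J.-L. Joly, G. M\'etivier and J. Rauch, \emph{Trilinear compensated
compactness and nonlinear geometric optics}, Ann. of Math. (2) \textbf{142}
(1995), 121--169.

\bibitem{KMPW}
B. Krause, M. Mirek, S. Peluse and J. Wright, \emph{Polynomial progressions in
topological fields}, Forum Math. Sigma \textbf{12} (2024).

\bibitem{LP}
P.-L. Lions and T. Paul, \emph{Sur les mesures de Wigner}, Rev. Mat.
Iberoamericana \textbf{9} (1993), 553--618.

\bibitem{Mu}
F. Murat, \emph{Compacit\'e par compensation}, Ann. Scuola Norm. Sup. Pisa Cl.
Sci. (4) \textbf{5} (1978), 489--507.

\bibitem{PP}
J.V. Pereira and L. Pirio, \emph{An invitation to web geometry}, IMPA
Monographs, vol.~2, Springer, Cham, 2015.

\bibitem{Ta}
L. Tartar, \emph{Compensated compactness and applications to partial
differential equations}, Nonlinear analysis and mechanics: Heriot-Watt
Symposium, Vol. IV, Pitman, Boston, 1979, pp.~136--212.

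\end{thebibliography}

\end{document}
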